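\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{literaturetheorem}{Theorem}
\renewcommand{\theliteraturetheorem}{\Alph{literaturetheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\seg}[1]{\lVert #1\rVert_{\mathrm{seg}}}
\newcommand{\op}[1]{\lVert #1\rVert_{\mathrm{op}}}
\DeclareMathOperator{\PSL}{PSL}
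\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Circ}{Circ}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\sgn}{sgn}

\title{Binary Sequences with Optimal Second-Order Correlation\\ via Regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the autocorrelations of sequences of signs.
We construct one infinite sequence $x$ such that, for every $N$, all sums $\sum_{t=a}^b x_tx_{t+u}$ with $u\ge1$ that involve only the first $N$ terms are $O(\sqrt N)$.
This matches the lower bound of Alon, Kohayakawa, Mauduit, Moreira and R\"odl (2006).
The minimum of the Mauduit--S\'ark\"ozy correlation measure of order two is therefore $\Theta(\sqrt N)$.

\smallskip
In particular, there are binary sequences of every length $N$ with peak sidelobe level $O(\sqrt N)$.
For both quantities, the best previous upper bounds known to us have the order $\sqrt{N\log N}$ of a random sequence, which goes back to Moon and Moser (1968).
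A randomized algorithm finds sequences with our guarantee in expected polynomial time.

\smallskip
The proof adapts the square-root regularized maximum that Wengiel (2026) uses for online discrepancy.
We combine two copies of this potential, one on lags and one on frequencies, and cancel the frequency part of the error by correlated resampling.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:Introduction}

Given signs $x_0,\ldots,x_{N-1}\in\{\pm1\}$ with $N\ge2$, the \emph{aperiodic autocorrelation} at lag $u$ and the \emph{peak sidelobe level} are
\[
 c_u\coloneqq\sum_{t=0}^{N-1-u}x_tx_{t+u},
 \qquad
 \PSL(x;N)\coloneqq\max_{1\le u<N}|c_u|.
\]
Sequences with small peak sidelobe level are used for pulse compression and synchronization; see Schmidt's survey \cite{Schmidt16}. The \emph{correlation measure of order two} of Mauduit and S\'ark\"ozy \cite{MS97} also includes every truncation of these sums:
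\[
 C_2(x;N)\coloneqq\max\left\{\left|\sum_{t=a}^b x_tx_{t+u}\right|:
 u\ge1,\ 0\le a\le b\le N-1-u\right\}.
\]
Thus $\PSL(x;N)\le C_2(x;N)$. For a longer sequence $x$, both symbols refer to its first $N$ terms.

Moon and Moser \cite{MoonMoser68} showed that a random sequence has peak sidelobe level $O(\sqrt{N\log N})$. Cassaigne, Mauduit and S\'ark\"ozy \cite{CMS02} proved the same bound for $C_2$. In the other direction, Alon, Kohayakawa, Mauduit, Moreira and R\"odl established the following estimate.

\begin{literaturetheorem}[{\cite{AKMMR06}}]
\label{thm:Lower}
Every $x\in\{\pm1\}^N$ with $N\ge3$ satisfies $C_2(x;N)\ge\sqrt{\lfloor N/3\rfloor/2}$.
\end{literaturetheorem}

These results leave a factor $\sqrt{\log N}$ undetermined in the minimum of $C_2$. Even for the smaller quantity $\PSL$, it is a long-standing question whether the order $\sqrt N$ is attainable \cite{JY06,Schmidt16}.

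\paragraph{Autocorrelation as a balancing problem.}
Appending the sign $x_t$ adds the vector
\[
 x_t\,(x_{t-1},x_{t-2},\ldots,x_0,0,\ldots)
\]
to the list of autocorrelations. We therefore have to balance $N$ bounded vectors in dimension $N$. Random signs lose a factor $\sqrt{\log N}$ in such problems, and discrepancy theory has two ways to remove it. Spencer's theorem \cite{Spencer85} applies when the vectors are fixed in advance. The online theorems of Bansal and Spencer \cite{BS20} and Wengiel \cite{Wengiel26} apply when each vector is fresh and random.

Neither hypothesis holds here. Each vector is a shift of the signs already chosen, so the constraints are quadratic. Can the logarithm still be removed?

\subsection{Main results}
\label{sec:MainResults}

Our first result removes it at all lengths simultaneously. Throughout, $C$ denotes a positive absolute constant whose value may change between occurrences.

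\begin{theorem}[One sequence for all lengths]
\label{thm:Main}
There is an infinite sequence $x_0,x_1,\ldots\in\{\pm1\}$ such that
\[
 C_2(x;N)\le C\sqrt N\qquad\text{for every }N\ge2.
\]
\end{theorem}

Together with Theorem~\ref{thm:Lower}, this determines the order of the minimum.

\begin{corollary}[Minimum correlation measure]
\label{cor:Minimum}
As $N\to\infty$,
\[
 \min_{x\in\{\pm1\}^N}C_2(x;N)=\Theta(\sqrt N).
\]
\end{corollary}

The proof is constructive. Section~\ref{sec:Implementation} specifies the real-arithmetic model used in the next statement.

\begin{theorem}[Efficient construction]
\label{thm:Algorithm}
There is a randomized algorithm which, given $N\ge2$, outputs $x\in\{\pm1\}^N$ with $C_2(x;N')\le C\sqrt{N'}$ for all $2\le N'\le N$. The output is always correct, and the expected number of operations is polynomial in $N$.
\end{theorem}

\paragraph{Splitting a Gaussian vector.}
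The logarithm disappears in one step of the argument, which we state separately. Call an orthogonal $m\times m$ matrix $H$ \emph{flat} if $H_{ij}^2\le2/m$ for all $i,j$. Define the norm
\begin{equation}\label{eq:nu}
 \nu(\xi)\coloneqq\min\bigl\{\norm\beta_\infty+\norm{H\gamma}_\infty:\ \xi=\beta+\gamma\bigr\},
 \qquad\xi\in\R^m.
\end{equation}

\begin{theorem}[Two-basis splitting]
\label{thm:Splitting}
Let $H$ be flat and let $\xi\sim N(0,S)$ in $\R^m$. Then
\[
 \E\,\nu(\xi)\le7\left(\frac{\tr S^4}{m}\right)^{1/8}.
\]
\end{theorem}

For $S=I$, both $\norm\xi_\infty$ and $\norm{H\xi}_\infty$ are of order $\sqrt{\log m}$, while the theorem bounds $\E\,\nu(\xi)$ by $7$. We prove Theorem~\ref{thm:Splitting} in Section~\ref{sec:Regularization} and Theorem~\ref{thm:Main} in Section~\ref{sec:Construction}.

\paragraph{Proof strategy.}
We maintain a sequence and resample it repeatedly at geometrically decreasing rates. Theorem~\ref{thm:Splitting} divides the fluctuation created by each round into two parts. The first has small partial autocorrelations, and we keep it. The second is a matrix of small operator norm, and we cancel it in the next round by choosing the covariance of the new signs.

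\subsection{Comparison with previous work}
\label{sec:RelatedWork}

Table~\ref{tab:Comparison} lists the closest bounds known to us.

\paragraph{Probabilistic and greedy bounds.}
For a random sequence, Mercer \cite{Mercer06} and Alon, Litsyn and Shpunt \cite{ALS10} refined the estimate of Moon and Moser. Schmidt \cite{Schmidt14,Schmidt17} proved that both $\PSL$ and $C_2$ are asymptotic to $\sqrt{2N\log N}$ in probability; the order of the latter was determined in \cite{AKMMR07}. Schmidt \cite{Schmidt12} also gave a deterministic construction with $\PSL\le\sqrt{2N\log(2N)}$, based on conditional expectations. Mercer \cite{Mercer16} improved the existence bound in its second-order term.

\paragraph{Algebraic and analytic constructions.}
Character sums give $C_2=O(\sqrt N\log N)$ for Legendre sequences \cite{MS97}, and a peak sidelobe bound of the same order for $m$-sequences \cite{Sarwate84}. Jedwab and Yoshida \cite{JY06} examined the often repeated claim that $m$-sequences achieve $O(\sqrt N)$ and found no proof of it.

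Merit factors and flat Littlewood polynomials \cite{BBMST20} control the mean square of the autocorrelations. A bound $\sum_uc_u^2=O(N^2)$, or even $o(N^2)$, does not by itself limit the largest term to $O(\sqrt N)$.

\paragraph{Regularization.}
Our potential is built from the $\ell_{1/2}$-regularized maximum. Allen-Zhu, Liao and Orecchia \cite{ALO15} used this regularizer for spectral sparsification, and Pesenti and Vladu \cite{PV23} used it for offline discrepancy. Wengiel \cite{Wengiel26} showed that it gives horizon-independent online bounds, and that work is our starting point. Kathuria \cite{Kathuria26} uses the same regularizer for the Matrix Spencer problem. In these discrepancy results, the quantities being controlled are linear in the signs.

Theorem~\ref{thm:Splitting} is in the spirit of the Kashin representations of Lyubarskii and Vershynin \cite{LV10}. Their argument assumes an uncertainty principle for sets of linear size. That principle fails for the standard and Fourier bases \cite{DS89}; see Remark~\ref{rem:Comb}.

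\begin{table}[t]
\centering
\caption{Upper bounds for sequences of $N$ signs. A bound on $C_2$ implies the same bound on $\PSL$. Logarithms are natural.}
\label{tab:Comparison}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabularx}{\textwidth}{@{}l l X@{}}
\toprule
\textbf{Work} & \textbf{Quantity} & \textbf{Guarantee and scope}\\
\midrule
Moon--Moser \cite{MoonMoser68} & $\PSL$ & $O(\sqrt{N\log N})$; random sequences.\\
Schmidt \cite{Schmidt12} & $\PSL$ & $\sqrt{2N\log(2N)}$; deterministic construction.\\
Mercer \cite{Mercer16} & $\PSL$ & $\sqrt{2N(\log N-\log\log N+O(1))}$; existence.\\
\midrule
Mauduit--S\'ark\"ozy \cite{MS97} & $C_2$ & $O(\sqrt N\log N)$; Legendre sequences.\\
Schmidt \cite{Schmidt17} & $C_2$ & $(1+o(1))\sqrt{2N\log N}$; random sequences.\\
\textbf{This work, Theorem~\ref{thm:Main}} & $C_2$ & $O(\sqrt N)$; one sequence for all $N$; optimal order.\\
\bottomrule
\end{tabularx}
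\end{table}

\subsection{Application to the peak sidelobe problem}
\label{sec:PSL}

\begin{corollary}[Peak sidelobe level]
\label{cor:PSL}
For every $N\ge2$, there is $x\in\{\pm1\}^N$ whose aperiodic and periodic autocorrelations at all lags $1\le u<N$ have magnitude at most $C\sqrt N$.
\end{corollary}

Indeed, $|c_u|\le C_2(x;N)$, and the periodic autocorrelation at lag $u$ equals $c_u+c_{N-u}$. This answers the question about the order $\sqrt N$ affirmatively. We do not prove a matching lower bound for $\PSL$; see Section~\ref{sec:Questions}.

\section{Technical overview and preliminaries}
\label{sec:Overview}

\paragraph{Notation.}
Vectors and matrices are real, finitely supported, and indexed from zero. We write $\odot$ for the entrywise product and $M^\circ$ for the matrix $M$ with its main diagonal set to zero. The letter $G$ always denotes a standard Gaussian vector that is independent of all other random variables. For a vector $p$, put
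\[
 \widehat p(\theta)\coloneqq\sum_tp_te^{2\pi it\theta},
 \qquad
 \norm{\widehat p}_{16}\coloneqq\left(\int_0^1|\widehat p(\theta)|^{16}\,d\theta\right)^{1/16}.
\]
Without a hat, $\norm p_8$ and $\norm p_\infty$ are the usual sequence norms.

\paragraph{Two norms on matrices.}
Besides the operator norm $\op M$, we use the \emph{segment norm}
\[
 \seg M\coloneqq\max_{u\in\Z}\ \max_{a\le b}\left|\sum_{t=a}^bM_{t,t+u}\right|,
\]
where entries with a negative index are zero. For $x\in\{\pm1\}^N$, we have
\begin{equation}\label{eq:C2seg}
 C_2(x;N)=\seg{(xx^\top)^\circ}.
\end{equation}
Both norms are invariant under transposition. Neither increases when a matrix is restricted to a product of two intervals. Deleting the main diagonal does not increase the segment norm and at most doubles the operator norm.

For $n\ge1$ and $\Lambda\ge3$, we combine them in the norm
\begin{equation}\label{eq:N}
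 \Nc_{n,\Lambda}(M)\coloneqq\inf\bigl\{n^{-1/2}\seg B+\Lambda\op\Gamma:\ M=B+\Gamma\bigr\}.
\end{equation}
This norm is invariant under transposition and satisfies $\Nc_{n,\Lambda}(M^\circ)\le2\Nc_{n,\Lambda}(M)$. If $M$ is supported on a product of two intervals, the infimum is attained by matrices with the same property.

\paragraph{Errors that can be cancelled.}
Suppose that $(xx^\top)^\circ=B+\Gamma$ and that $\op\Gamma$ is a small multiple of $r^2$. Replace each sign, independently with probability $r$, by the corresponding entry of a centered random sign vector with covariance $I+\Theta$. The new matrix $(xx^\top)^\circ$ has expectation $(1-r)^2(B+\Gamma)+r^2\Theta$. Every symmetric $\Theta$ with zero diagonal and small operator norm is available, so we can cancel $\Gamma$ exactly in expectation. What remains is a multiple of $B$ and a new fluctuation.

\paragraph{Controlling the fluctuation.}
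The regularized maximum approximates $\norm\cdot_\infty$ on $\R^m$ within $O(\sqrt m/\eta)$. Its second-order remainder is of order $\eta\sum_jz_j^{3/2}$, where $z$ is the maximizing probability vector. If $z$ is spread out, this is $O(\eta/\sqrt m)$, and no logarithm is lost. In \cite{Wengiel26}, the larger remainder of a concentrated $z$ is absorbed by the inward drift that a fresh random vector provides.

We have no fresh vector, but we may discard any error that is small in the frequency basis. We therefore take the infimal convolution of the potential with a second copy in that basis. Its Hessian is dominated by a diagonal matrix in each basis, and this forces a remainder $O(\eta/\sqrt m)$ at every point. As in Spencer's iteration \cite{Spencer85}, later rounds change fewer signs, so the errors that we keep are summable.

\paragraph{Standard tools.}
The next two lemmas collect classical facts. The first inequality below is due to Maurey and Pisier \cite{Pisier86}; for symmetrization and decoupling, see \cite[Chapter~6]{Vershynin18}. For $\tau>0$, the \emph{soft threshold} $\mathsf s_\tau$ applies $w\mapsto\sgn(w)\max\{|w|-\tau,0\}$ to each coordinate.

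\begin{lemma}[Comparison inequalities]
\label{lem:Comparison}
Let $\norm\cdot$ be a seminorm on a finite-dimensional space $E$, and let $a_t,a_{st}\in E$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \label{item:Pisier} Rotation.
Let $\xi,\xi'$ be independent copies of a centered Gaussian vector. Let $f$ be an $E$-valued $C^1$ map with bounded derivative, or a soft threshold. Then
\[
 \E\norm{f(\xi)-\E f(\xi)}\le\frac\pi2\,\E\norm{f'(\xi)\xi'}.
\]
\item \label{item:Domination} Domination.
If $\xi\sim N(0,\Sigma)$ with $\Sigma\preceq I$, then $\E\norm{\sum_t\xi_ta_t}\le\E\norm{\sum_tG_ta_t}$.
\item \label{item:Symmetrization} Symmetrization.
If the $\zeta_t$ are independent, bounded and centered, then
\[
 \E\norm{\textstyle\sum_t\zeta_ta_t}\le\sqrt{2\pi}\,\E\norm{\textstyle\sum_tG_t\zeta_ta_t}.
\]
\item \label{item:Decoupling} Decoupling.
If, in addition, $\zeta'$ is an independent copy of $\zeta$, then
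\[
 \E\norm{\textstyle\sum_{s\ne t}\zeta_s\zeta_ta_{st}}
 \le4\,\E\norm{\textstyle\sum_{s\ne t}\zeta_s\zeta'_ta_{st}}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{item:Pisier}, put $\xi_\theta\coloneqq\xi\sin\theta+\xi'\cos\theta$. Then $f(\xi)-f(\xi')=\int_0^{\pi/2}f'(\xi_\theta)\dot\xi_\theta\,d\theta$. This also holds for $\mathsf s_\tau$, since each coordinate of $\xi_\theta$ equals $\pm\tau$ for only finitely many $\theta$ in this interval. The pair $(\xi_\theta,\dot\xi_\theta)$ has the law of $(\xi,\xi')$, and Jensen's inequality in $\xi'$ gives the claim.

For \ref{item:Domination}, add an independent $N(0,I-\Sigma)$ vector and apply Jensen's inequality. For \ref{item:Symmetrization}, insert the independent signs $\sgn G_t$ at the cost of a factor two, and use $\E|G_t|=\sqrt{2/\pi}$.

For \ref{item:Decoupling}, let $U$ be a uniformly random set of indices. The sum on the left is four times the average over $U$ of its part with $s\in U$ and $t\notin U$. For fixed $U$, this part has the same law after $\zeta_t$ is replaced by $\zeta'_t$. It is then the conditional expectation of the sum on the right, given $(\zeta_s)_{s\in U}$ and $(\zeta'_t)_{t\notin U}$.
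\end{proof}

The second lemma inverts the arcsine law by an entrywise sine, as in Krivine's proof of Grothendieck's inequality \cite{Krivine79}.

\begin{lemma}[Prescribed correlations]
\label{lem:Arcsine}
Let $\Theta$ be symmetric with zero diagonal and $\op\Theta\le1/4$. Define $\Sigma_{tt}\coloneqq1/2$ and $\Sigma_{st}\coloneqq\sin(\pi\Theta_{st}/2)$ for $s\ne t$. Then $0\prec\Sigma\preceq I$. If $W\sim N(0,\Sigma)$ and $y_t\coloneqq\erf(W_t)$, then
\[
 \E y=0,\qquad\E(yy^\top)^\circ=\Theta.
\]
\end{lemma}
\begin{proof}
The matrix $M\odot M'$ is a submatrix of $M\otimes M'$, so $\op{M\odot M'}\le\op M\op{M'}$. The sine series now gives $\op{\Sigma-I/2}\le\sinh(\pi/8)<1/2$.

We have $y_t=\E[\sgn(W_t+G_t/\sqrt2)\mid W]$. The variables $W_t+G_t/\sqrt2$ are standard Gaussian, with correlations $\Sigma_{st}$ for $s\ne t$. Hence $\E y_t=0$ and $\E y_sy_t=(2/\pi)\arcsin\Sigma_{st}=\Theta_{st}$.
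\end{proof}

\section{A regularization in two bases}
\label{sec:Regularization}

Fix a flat $m\times m$ matrix $H$ and a parameter $\eta>0$. For $w\in\R^m$, define
\[
 F(w)\coloneqq\max_{z}\left\{\langle z^+-z^-,w\rangle+\frac2\eta\sum_{j=1}^{2m}\sqrt{z_j}\right\},
\]
where $z=(z^+,z^-)$ ranges over the probability vectors in $\R^{2m}$. This is the uncapped potential of \cite{Wengiel26}. Our potential is
\begin{equation}\label{eq:Phi}
 \Phi(\xi)\coloneqq\min_{\beta\in\R^m}\bigl\{F(\beta)+F(H(\xi-\beta))\bigr\}.
\end{equation}

\subsection{Geometry of the potential}

The first lemma records the properties of $F$ that we need; compare \cite{PV23,Wengiel26}.

\begin{lemma}[Regularized maximum]
\label{lem:F}
The function $F$ is smooth, $F(w)\ge\norm w_\infty$, and $F(0)=2\sqrt{2m}/\eta$. For every $w$, there is a diagonal matrix $D$ with
\[
 0\prec\nabla^2F(w)\preceq D,\qquad\tr D^{2/3}\le(2\eta)^{2/3}.
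\]
\end{lemma}
\begin{proof}
The lower bound follows by testing a vertex of the simplex, and the value at zero follows from Cauchy--Schwarz.

Put $g\coloneqq(w,-w)$. The objective is strictly concave, and the square root has infinite slope at zero. The maximizer is therefore unique and positive. It equals $z_j=\eta^{-2}(\lambda-g_j)^{-2}$, where $\lambda>\max_jg_j$ is determined by $\sum_jz_j=1$. By the implicit function theorem, $z$ is smooth in $w$, and $\nabla F=z^+-z^-$.

Differentiation gives $dz_j=2\eta z_j^{3/2}(dg_j-d\lambda)$ and $\sum_jdz_j=0$. With $\widetilde v\coloneqq(v,-v)$, it follows that
\[
 v^\top\nabla^2F(w)\,v=2\eta\min_{a\in\R}\sum_{j=1}^{2m}z_j^{3/2}(\widetilde v_j-a)^2.
\]
This is positive for $v\ne0$, because $\widetilde v$ is then not constant. Taking $a=0$ bounds it by $v^\top Dv$, where $D_{ii}\coloneqq2\eta[(z_i^+)^{3/2}+(z_i^-)^{3/2}]$. Finally, $D_{ii}^{2/3}\le(2\eta)^{2/3}(z_i^++z_i^-)$.
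\end{proof}

\subsection{A global bound on the second-order remainder}

The Hessian of $F$ can be concentrated on one coordinate. The next lemma shows that the Hessian of $\Phi$ cannot. Its proof uses the L\"owner--Heinz theorem: $0\preceq Z\preceq Z'$ implies $Z^{2/3}\preceq Z'^{2/3}$ \cite[Chapter~V]{Bhatia97}. A similar use of operator monotonicity appears in the quantum Chernoff bound \cite{ACMBMAV07}.

\begin{lemma}[Uniform Hessian bound]
\label{lem:Hessian}
The function $\Phi$ is smooth and convex, $\Phi\ge\nu$, and $\Phi(0)\le4\sqrt{2m}/\eta$. At every point, its Hessian $Z$ satisfies
\[
 \bigl(\tr Z^{4/3}\bigr)^{3/4}\le2\eta\left(\frac2m\right)^{3/4}.
\]
\end{lemma}
\begin{proof}
The objective in \eqref{eq:Phi} is jointly convex in $(\xi,\beta)$. As a function of $\beta$, it is coercive and has positive definite Hessian. Its minimizer is thus unique and smooth in $\xi$, so $\Phi$ is smooth and convex. The two bounds on $\Phi$ follow from Lemma~\ref{lem:F}.

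Fix $\xi$, let $\beta$ be the minimizer, and put $\gamma\coloneqq\xi-\beta$. An increment $v$ can be assigned entirely to either part:
\[
 \Phi(\xi+v)\le F(\beta+v)+F(H\gamma),
 \qquad
 \Phi(\xi+v)\le F(\beta)+F(H\gamma+Hv).
\]
Both inequalities are equalities at $v=0$. Comparing second derivatives there gives
\[
 0\preceq Z\preceq D_1,\qquad0\preceq Z\preceq H^\top D_2H,
\]
where $D_1$ and $D_2$ are the diagonal matrices from Lemma~\ref{lem:F} at $\beta$ and $H\gamma$.

The trace of a product of two positive semidefinite matrices is monotone in each factor. Hence
\begin{align*}
 \tr Z^{4/3}=\tr\bigl(Z^{2/3}Z^{2/3}\bigr)
 &\le\tr\bigl(D_1^{2/3}H^\top D_2^{2/3}H\bigr)\\
 &=\sum_{i,j}(D_1)_{jj}^{2/3}(D_2)_{ii}^{2/3}H_{ij}^2
 \le\frac2m\,(2\eta)^{4/3}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Splitting}]
Put $s\coloneqq(\tr S^4/m)^{1/8}$; we may assume $s>0$. H\"older's inequality for Schatten norms and Lemma~\ref{lem:Hessian} give, at every point,
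\[
 \tr(S\nabla^2\Phi)\le m^{1/4}s^2\cdot2\eta(2/m)^{3/4}=2^{7/4}\eta s^2/\sqrt m.
\]
Since the Hessian is bounded, Gaussian integration by parts yields
\[
 \E\Phi(\xi)=\Phi(0)+\frac12\int_0^1\E\tr\bigl(S\nabla^2\Phi(\sqrt\tau\,\xi)\bigr)\,d\tau
 \le\frac{4\sqrt{2m}}\eta+\frac{2^{3/4}\eta s^2}{\sqrt m}.
\]
For $\eta=2\sqrt m/s$, the right side is $(2^{3/2}+2^{7/4})s<7s$. Now use $\nu\le\Phi$.
\end{proof}

\subsection{Variance-sensitive refinement}

We need the part in the second basis to be much smaller than the coordinate standard deviations. This can be arranged by removing a bounded vector first.

\begin{lemma}[Small excess]
\label{lem:Excess}
Let $\xi\sim N(0,S)$ in $\R^m$, with $S_{ii}\le\sigma^2$ for all $i$ and $\sigma>0$. For $0<\delta<1$, put $\tau\coloneqq\sigma\sqrt{32\log(1/\delta)}$. Then $\norm{\xi-\mathsf s_\tau(\xi)}_\infty\le\tau$ and
\[
 \E\,\nu(\mathsf s_\tau(\xi))\le12\,\delta\left(\frac{\tr S^8}m\right)^{1/16}.
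\]
\end{lemma}
\begin{proof}
The first assertion is immediate. Let $\Pi$ be the coordinate projection onto $\{i:|\xi_i|>\tau\}$. The Gaussian tail bound gives $\E\tr\Pi\le2\delta^{16}m$.

The map $\mathsf s_\tau$ is odd, so $\E\,\mathsf s_\tau(\xi)=0$. By Lemma~\ref{lem:Comparison}\ref{item:Pisier}, it suffices to bound $(\pi/2)\E\,\nu(\Pi\xi')$. Conditionally on $\xi$, the vector $\Pi\xi'$ is Gaussian with covariance $\Pi S\Pi$. This matrix has rank at most $\tr\Pi$, and its ordered eigenvalues are at most those of $S$. By Cauchy--Schwarz,
\[
 \tr(\Pi S\Pi)^4\le(\tr\Pi)^{1/2}(\tr S^8)^{1/2}.
\]
Theorem~\ref{thm:Splitting} and Jensen's inequality now give
\[
 \E\,\nu(\mathsf s_\tau(\xi))
 \le\frac{7\pi}2\,(2\delta^{16})^{1/16}\left(\frac{\tr S^8}m\right)^{1/16},
\]
and $(7\pi/2)\,2^{1/16}<12$.
\end{proof}

\subsection{Gaussian matrices of rank one}

Every fluctuation in the construction will be compared with a matrix of the following form. We pass from vectors to diagonal segments by expanding each diagonal in the Haar basis.

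\begin{proposition}[Rank-one estimate]
\label{prop:RankOne}
Let $n$ be a power of two and let $\Lambda\ge3$. Let $b,q$ be fixed vectors supported on $\{0,\ldots,n-1\}$, with $\norm b_\infty\le2$. Then
\[
 \E\,\Nc_{n,\Lambda}\bigl((b\odot G)q^\top\bigr)
 \le C\left[\sqrt{\log\Lambda}\;\frac{\norm b_8\norm q_8}{n^{1/4}}
 +\frac{\norm{\widehat q}_{16}}{\Lambda\sqrt n}\right].
\]
\end{proposition}
\begin{proof}
We may assume $b,q\ne0$. Put $m\coloneqq8n$, regard $M\coloneqq(b\odot G)q^\top$ as an $m\times m$ matrix, and read indices modulo $m$. An ordinary diagonal segment of such a matrix consists of entries $(t,t+u)$ with $u$ fixed modulo $m$ and $t$ in an interval $J\subseteq\{0,\ldots,m-1\}$.

\emph{The frequency basis.}
Let $H$ be the Hartley matrix,
\[
 H_{ju}\coloneqq m^{-1/2}\bigl[\cos(2\pi ju/m)+\sin(2\pi ju/m)\bigr].
\]
It is orthogonal and flat. For $\gamma\in\R^m$, define $\Circ(\gamma)_{t,t+u}\coloneqq\gamma_u$. The singular values of this circulant matrix are the numbers $|\widehat\gamma(j/m)|$, and
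\[
 |\widehat\gamma(j/m)|^2=\frac m2\bigl[(H\gamma)_j^2+(H\gamma)_{-j}^2\bigr].
\]
Therefore
\begin{equation}\label{eq:Circulant}
 \op{\Circ(\gamma)}\le\sqrt m\,\norm{H\gamma}_\infty.
\end{equation}

\emph{The Haar expansion.}
For each dyadic interval $I\subseteq\{0,\ldots,m-1\}$ of length $m2^{-i}\ge2$, take the function equal to $1$ on its left half and $-1$ on its right half, and assign it level $i$. Add the constant function $1$ at level zero. These functions $h$ form an orthogonal basis, with at most $2^{i+1}$ members at level $i$. If $h$ has level $i$, write
\[
 L_h(\gamma)\coloneqq\frac{2^i}m\diag(h)\Circ(\gamma),
 \qquad
 \xi^h_u\coloneqq\sum_th(t)\,b_tG_t\,q_{t+u}.
\]
Expanding $t\mapsto M_{t,t+u}$ for each $u$ gives $M=\sum_hL_h(\xi^h)$.

On any interval $J$, we have $(2^i/m)|\sum_{t\in J}h(t)|\le1$, and this sum vanishes for all but at most two functions at each level. Consequently, any vectors $\beta^h$ satisfy
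\begin{equation}\label{eq:HaarSeg}
 \seg{\textstyle\sum_hL_h(\beta^h)}\le2\sum_i\ \max_{h\text{ at level }i}\norm{\beta^h}_\infty.
\end{equation}
For a single $h$ at level $i$, we have $\seg{L_h(\beta)}\le\norm\beta_\infty$. Also, \eqref{eq:Circulant} gives $\op{L_h(\gamma)}\le2^in^{-1/2}\norm{H\gamma}_\infty$. Thus, for every $e\in\R^m$,
\begin{equation}\label{eq:HaarN}
 \Nc_{n,\Lambda}(L_h(e))\le\Lambda\,2^in^{-1/2}\,\nu(e).
\end{equation}

\emph{Covariances.}
Fix $h$ at level $i$, with support $I$, and let $S$ be the covariance matrix of $\xi^h$. H\"older's inequality gives
\[
 S_{uu}=\sum_{t\in I}b_t^2q_{t+u}^2\le\sigma_i^2,
 \qquad\sigma_i\coloneqq(m2^{-i})^{1/4}\norm b_8\norm q_8.
\]
With $Q_{tu}\coloneqq q_{t+u}$, we have $S=Q^\top\diag(h(t)^2b_t^2)\,Q\preceq4Q^\top Q$. The matrix $Q$ is a row permutation of $\Circ(q)$, so its singular values are $|\widehat q(j/m)|$. The trigonometric polynomial $|\widehat q|^{16}$ has degree at most $8(n-1)<m$. Its average over the points $j/m$ therefore equals its integral, and
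\[
 (\tr S^8/m)^{1/16}\le2\norm{\widehat q}_{16}.
\]

\emph{Summation over levels.}
Put $\delta_i\coloneqq\Lambda^{-2}8^{-i}$ and $\tau_i\coloneqq\sigma_i\sqrt{32\log(1/\delta_i)}$. For $h$ at level $i$, let $e^h\coloneqq\mathsf s_{\tau_i}(\xi^h)$ and $\beta^h\coloneqq\xi^h-e^h$. By \eqref{eq:HaarSeg}, for every outcome,
\[
 \Nc_{n,\Lambda}\bigl(\textstyle\sum_hL_h(\beta^h)\bigr)
 \le2n^{-1/2}\displaystyle\sum_i\tau_i
 \le C\sqrt{\log\Lambda}\;n^{-1/4}\norm b_8\norm q_8.
\]
By \eqref{eq:HaarN} and Lemma~\ref{lem:Excess},
\[
 \sum_h\E\,\Nc_{n,\Lambda}(L_h(e^h))
 \le\sum_{i\ge0}2^{i+1}\cdot\Lambda2^in^{-1/2}\cdot24\,\delta_i\norm{\widehat q}_{16}
 =\frac{96\norm{\widehat q}_{16}}{\Lambda\sqrt n}.
\]
Adding the two bounds proves the proposition.
\end{proof}

\section{Construction of the sequence}
\label{sec:Construction}

This section proves Theorem~\ref{thm:Main}. The construction proceeds in stages. Each stage doubles the length of the sequence and halves the resampling rate of every existing position, so no final length has to be specified.

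\subsection{The invariant}

Define the \emph{shells} $R_0\coloneqq\{0\}$ and $R_l\coloneqq\{2^{l-1},\ldots,2^l-1\}$ for $l\ge1$. Put $V_T\coloneqq R_0\cup\cdots\cup R_T$, so that $|V_T|=2^T$. We write $v[l]$ for the restriction of a vector to $R_l$ and $M[l,k]$ for the restriction of a matrix to $R_l\times R_k$, both extended by zero.

At stage $T$, the \emph{age} of a pair $0\le l,k\le T$ is
\[
 d\coloneqq T-\min\{l,k\}.
\]
At most $2d+1$ ordered pairs have age $d$. The absolute constants $A_0$ and $A$ in the next definition are chosen in the proofs below.

\begin{definition}[States]
\label{def:State}
A \emph{stage-$T$ state} is a triple $(x,B,\Gamma)$, where $x\in\{\pm1\}^{V_T}$ and $B,\Gamma$ are symmetric matrices on $V_T$ with zero diagonal, such that
\[
 (xx^\top)^\circ=B+\Gamma
\]
and, for all $0\le l,k\le T$,
\begin{align}
 \op{\Gamma[l,k]}&\le8^{-d}/160,\label{eq:I1}\\
 \seg{B[l,k]}&\le A\,2^{\max\{l,k\}/2}\sum_{j=|l-k|}^d2^{-j/16},\label{eq:I2}\\
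 \norm{\widehat{x[l]}}_{16}&\le A_0\,2^{T-l/2}.\label{eq:I3}
\end{align}
\end{definition}

We will have $A_0\ge1$, so $x=(1)$ and $B=\Gamma=0$ form a stage-zero state.

\subsection{A resampling step}
\label{sec:Step}

Fix $T\ge1$ and a stage-$(T-1)$ state $(x,B,\Gamma)$. Extend all three objects by zero to $V_T$. Until the end of Section~\ref{sec:Fluctuation}, ages refer to stage $T$, and all probabilities refer to the step defined here. Put
\[
 r_t\coloneqq2^{l-T}\quad(t\in R_l),
 \qquad
 \Theta_{st}\coloneqq-\frac{(1-r_s)(1-r_t)}{r_sr_t}\,\Gamma_{st}.
\]
The factor multiplying $\Gamma_{st}$ is constant on each block $R_l\times R_k$ and has magnitude at most $4^d$. A nonzero block of $\Gamma$ has $d\ge1$, and its age at the previous stage was $d-1$. Hence \eqref{eq:I1} gives
\[
 \op\Theta\le\sum_{d\ge1}(2d+1)\,4^d\,\frac{8^{-(d-1)}}{160}
 =\frac1{20}\sum_{d\ge1}(2d+1)2^{-d}=\frac14.
\]

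Sample $W$ and $y$ as in Lemma~\ref{lem:Arcsine}, and put
\[
 p_t\coloneqq(1-r_t)x_t+r_ty_t\in[-1,1].
\]
Conditionally on $W$, choose independent signs $x'_t$ with means $p_t$. The choice of $\Theta$ cancels $\Gamma$: for $s\ne t$,
\begin{equation}\label{eq:Mean}
 \E x'_sx'_t=\E p_sp_t
 =(1-r_s)(1-r_t)(B_{st}+\Gamma_{st})+r_sr_t\Theta_{st}
 =(1-r_s)(1-r_t)B_{st}.
\end{equation}

Write $\zeta\coloneqq x'-p$. Conditionally on $W$, the coordinates of $\zeta$ are independent and centered, and $|\zeta_t|\le2$. Their conditional variances satisfy $1-p_t^2\le4r_t$. Indeed, $|p_t|\ge1-2r_t$ on the old shells, and $r_t=1$ on the new shell. Therefore
\begin{equation}\label{eq:Eighth}
 \E\zeta_t^8\le256\,r_t.
\end{equation}

\begin{lemma}[Fourier moments]
\label{lem:Fourier}
There is an absolute constant $C_0\ge1$ such that, for $0\le l\le T$,
\[
 \E\norm{\widehat{y[l]}}_{16}+\E\norm{\widehat{\zeta[l]}}_{16}\le C_0\,2^{l/2}.
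\]
\end{lemma}
\begin{proof}
Let $b$ be fixed and supported on $R_l$, with $\norm b_\infty\le2$. For each $\theta$, the real and imaginary parts of $\widehat{b\odot G}(\theta)$ are centered Gaussian variables of variance at most $4\cdot2^l$. Jensen's inequality and Fubini's theorem give $\E\norm{\widehat{b\odot G}}_{16}\le C2^{l/2}$.

Parts \ref{item:Pisier} and \ref{item:Domination} of Lemma~\ref{lem:Comparison} reduce the estimate for $y$ to this bound, with $b=\erf'(W)[l]$. Here we use $|\erf'|\le2/\sqrt\pi<2$. Part \ref{item:Symmetrization}, applied conditionally on $W$, does the same for $\zeta$, with $b=\zeta[l]$.
\end{proof}

We now fix $A_0\coloneqq16C_0$.

\subsection{The fluctuation}
\label{sec:Fluctuation}

Define
\[
 \Xi\coloneqq(x'x'^\top)^\circ-\E(x'x'^\top)^\circ.
\]
Let $K\ge3$ be a constant to be chosen later. For a pair $(l,k)$ of age $d$, abbreviate
\[
 n\coloneqq2^{\max\{l,k\}},\qquad\Lambda\coloneqq K8^d,\qquad\Nc\coloneqq\Nc_{n,\Lambda}.
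\]
These quantities are symmetric in $l$ and $k$.

\begin{lemma}[Fluctuation of a block]
\label{lem:Block}
There is an absolute constant $C_1$, independent of $K$, such that
\[
 \E\,\Nc(\Xi[l,k])\le C_1\,2^{-d/8}\sqrt{\log\Lambda}
 \qquad(0\le l,k\le T).
\]
\end{lemma}
\begin{proof}
Call a random pair of vectors $(b,q)$ \emph{admissible} if $\norm b_\infty,\norm q_\infty\le2$ and
\[
 \E b_t^8\le256\,r_t\quad(t\in V_T),
 \qquad
 \E\norm{\widehat{q[j]}}_{16}\le A_0\,2^{T-j/2}\quad(0\le j\le T).
\]
We first show that every admissible pair satisfies
\begin{equation}\label{eq:Admissible}
 \E\,\Nc\bigl((b\odot G)[l]\;q[k]^\top\bigr)\le C\,2^{-d/8}\sqrt{\log\Lambda}.
\end{equation}
Condition on $(b,q)$ and apply Proposition~\ref{prop:RankOne}. We have $\E\norm{b[l]}_8\le2\cdot2^{(2l-T)/8}$ and, for every outcome, $\norm{q[k]}_8\le2\cdot2^{k/8}$. Since $2l+k-2\max\{l,k\}\le\min\{l,k\}$, it follows that
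\[
 n^{-1/4}\,\E\bigl(\norm{b[l]}_8\norm{q[k]}_8\bigr)
 \le4\cdot2^{(2l+k-T-2\max\{l,k\})/8}\le4\cdot2^{-d/8}.
\]
The other term is bounded by
\[
 \frac{\E\norm{\widehat{q[k]}}_{16}}{\Lambda\sqrt n}\le\frac{A_0\,2^{T-k}}\Lambda\le A_0\,4^{-d}.
\]
This proves \eqref{eq:Admissible}.

Consider the seminorm $\norm M_*\coloneqq\Nc(M^\circ[l,k])\le2\Nc(M[l,k])$. Applying \eqref{eq:Admissible} to both $(l,k)$ and $(k,l)$, and transposing, gives
\begin{equation}\label{eq:Star}
 \E\norm{(b\odot G)q^\top}_*+\E\norm{q(b\odot G)^\top}_*\le C\,2^{-d/8}\sqrt{\log\Lambda}
\end{equation}
for every admissible pair.

Since $x'=p+\zeta$, the matrix $\Xi$ agrees off the diagonal with
\[
 \bigl(pp^\top-\E pp^\top\bigr)+\bigl(\zeta p^\top+p\zeta^\top\bigr)+\zeta\zeta^\top.
\]
We reduce each of these three terms to \eqref{eq:Star}. The vector $q=p$ meets the Fourier condition. Indeed, \eqref{eq:I3} at stage $T-1$ and Lemma~\ref{lem:Fourier} give
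\[
 \E\norm{\widehat{p[j]}}_{16}\le A_0\,2^{T-1-j/2}+C_0\,2^{j/2}\le A_0\,2^{T-j/2}.
\]

For the first term, regard $pp^\top$ as a function of $W$. Its derivative in a direction $W'$ is
\[
 (b\odot W')p^\top+p(b\odot W')^\top,\qquad b_t\coloneqq r_t\erf'(W_t).
\]
Since $|b_t|\le2r_t$, the pair $(b,p)$ is admissible. Apply Lemma~\ref{lem:Comparison}\ref{item:Pisier}, and then use part \ref{item:Domination}, conditionally on $W$, to replace $W'$ by $G$.

For the second term, apply Lemma~\ref{lem:Comparison}\ref{item:Symmetrization} conditionally on $W$. This replaces $\zeta$ by $\zeta\odot G$. The pair $(\zeta,p)$ is admissible by \eqref{eq:Eighth}.

For the third term, the seminorm ignores the diagonal. Conditionally on $W$, Lemma~\ref{lem:Comparison}\ref{item:Decoupling} therefore replaces $\zeta\zeta^\top$ by $\zeta\zeta'^\top$, where $\zeta'$ is a conditionally independent copy. Conditionally on $(W,\zeta')$, part \ref{item:Symmetrization} then replaces $\zeta$ by $\zeta\odot G$. The pair $(\zeta,\zeta')$ is admissible by \eqref{eq:Eighth} and Lemma~\ref{lem:Fourier}.

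Each reduction costs an absolute factor, and the lemma follows.
\end{proof}

\begin{proposition}[Preservation of the invariant]
\label{prop:Step}
There is an absolute constant $A$ such that, with probability at least $1/2$, the vector $x'$ belongs to a stage-$T$ state $(x',B',\Gamma')$.
\end{proposition}
\begin{proof}
Put $\theta_d\coloneqq A_1\sqrt{\log K}\,2^{-d/16}$. Since $\log\Lambda\le(1+3d)\log K$, Lemma~\ref{lem:Block} and Markov's inequality give
\[
 \Prob\bigl(\Nc(\Xi[l,k])>\theta_d\text{ for some }l,k\bigr)
 \le\frac{C_1}{A_1}\sum_{d\ge0}(2d+1)\sqrt{1+3d}\;2^{-d/16}.
\]
Choose $A_1\ge1$ so that this is at most $1/4$; the choice does not depend on $K$. Next choose $K\ge3$ with $4A_1\sqrt{\log K}/K\le1/160$, and set $A\coloneqq2A_1\sqrt{\log K}$.

By Lemma~\ref{lem:Fourier} and Markov's inequality, the bound
\[
 \norm{\widehat{y[l]}}_{16}+\norm{\widehat{\zeta[l]}}_{16}\le8C_0\,2^{T-l/2}
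\]
fails with probability at most $2^{l-T}/8$. The sum of these probabilities over $l\le T$ is less than $1/4$. Suppose that none of these failures occurs and that $\Nc(\Xi[l,k])\le\theta_d$ for all $l,k$.

On $R_l$, we have $x'_t=(1-r_t)x_t+r_ty_t+\zeta_t$ with constant $r_t\in[0,1]$. Hence
\[
 \norm{\widehat{x'[l]}}_{16}\le A_0\,2^{T-1-l/2}+8C_0\,2^{T-l/2}=A_0\,2^{T-l/2},
\]
which is \eqref{eq:I3}.

For each $l\le k$, choose a decomposition of $\Xi[l,k]$ that is supported on this block and has cost at most $2\theta_d$ in \eqref{eq:N}. The factor two leaves room for approximate computation. If $l<k$, use the transposed decomposition for $\Xi[k,l]$. If $l=k$, average each part with its transpose and delete its diagonal. This preserves the sum, since $\Xi[l,l]$ is symmetric with zero diagonal.

We obtain $\Xi=B^*+\Gamma'$, with both parts symmetric and of zero diagonal, and
\[
 \seg{B^*[l,k]}\le2\theta_d\sqrt n=A\,2^{\max\{l,k\}/2}\,2^{-d/16},
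 \qquad
 \op{\Gamma'[l,k]}\le\frac{4\theta_d}\Lambda\le\frac{8^{-d}}{160}.
\]
The second bound is \eqref{eq:I1}. Define
\[
 B'_{st}\coloneqq(1-r_s)(1-r_t)B_{st}+B^*_{st}.
\]
By \eqref{eq:Mean}, we have $(x'x'^\top)^\circ=B'+\Gamma'$.

The factor $(1-r_s)(1-r_t)$ is a constant in $[0,1]$ on each block. If $l,k<T$, the bound on $B^*[l,k]$ therefore adds the term $j=d$ to the previous sum in \eqref{eq:I2}. If $\max\{l,k\}=T$, then $B[l,k]=0$ and $d=|l-k|$, so this term is the entire sum. Thus \eqref{eq:I2} holds as well.
\end{proof}

\subsection{Passing to the limit}

\begin{lemma}[Old prefixes]
\label{lem:Prefix}
Let $(x,B,\Gamma)$ be a stage-$T$ state. If $N\ge2$ and $T\ge2\lceil\log_2N\rceil$, then $C_2(x;N)\le C\sqrt N$.
\end{lemma}
\begin{proof}
Put $L\coloneqq\lceil\log_2N\rceil$. By \eqref{eq:C2seg} and the triangle inequality,
\[
 C_2(x;N)\le C_2(x;2^L)\le\sum_{l,k\le L}\bigl(\seg{B[l,k]}+\seg{\Gamma[l,k]}\bigr).
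\]
By \eqref{eq:I2}, the terms involving $B$ contribute at most
\[
 C\sum_{l,k\le L}2^{\max\{l,k\}/2}\,2^{-|l-k|/16}\le C\,2^{L/2}.
\]
Each of these blocks has age at least $L$. A diagonal segment in such a block has at most $2^L$ entries, each bounded by the operator norm. By \eqref{eq:I1}, the terms involving $\Gamma$ contribute at most $(L+1)^2\,2^L8^{-L}\le1$. Finally, $2^L<2N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
By Proposition~\ref{prop:Step} and induction, there is a stage-$T$ state for every $T$. Denote its sign vector by $x^{(T)}$. A diagonal argument gives a subsequence along which every coordinate is eventually constant. Let $x$ be the limit.

For each $N$, the first $N$ terms of $x$ agree with those of $x^{(T)}$ for arbitrarily large $T$. Lemma~\ref{lem:Prefix} gives $C_2(x;N)\le C\sqrt N$.
\end{proof}

\section{Implementation of the construction}
\label{sec:Implementation}

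We count real arithmetic operations, comparisons, evaluations of $\sqrt{\cdot}$, $\sin$ and $\erf$, and samples of standard Gaussian or uniform variables at unit cost. We make no claim about bit complexity.

\begin{proof}[Proof of Theorem~\ref{thm:Algorithm}]
Run the construction up to stage $2\lceil\log_2N\rceil$ and output the first $N$ signs. Lemma~\ref{lem:Prefix} applies to every $2\le N'\le N$. There are $O(\log N)$ stages, and every vector has length less than $4N^2$.

One attempt at a stage samples $W$ through a Cholesky factorization and then samples $x'$. The matrix $\Xi$ is explicit by \eqref{eq:Mean}. For each $l\le k$, minimize
\[
 n^{-1/2}\seg{\Xi[l,k]-X}+\Lambda\op X
\]
over matrices $X$ supported on $R_l\times R_k$. This is an unconstrained convex problem. The segment norm is a maximum of polynomially many linear forms. The Lipschitz constant of the objective, the norm of a minimizer, and $1/\theta_d$ are polynomially bounded in $N$. The ellipsoid method therefore finds, in polynomial time, a matrix $X$ and a certified upper bound on its objective value that is within $\theta_d$ of the optimum.

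Accept the attempt if every certified bound is at most $2\theta_d$ and $x'$ satisfies \eqref{eq:I3}. The latter can be checked exactly, because $\norm{\widehat v}_{16}^{16}$ is the sum of the squared coefficients of $\widehat v^{\,8}$.

The proof of Proposition~\ref{prop:Step} shows that an accepted attempt produces a valid state, and that each attempt is accepted with probability at least $1/2$. We repeat a stage until it is accepted, which takes at most two attempts in expectation.
\end{proof}

\section{Lower bounds, sharpness, and further questions}
\label{sec:Sharpness}

\subsection{The matching lower bound}

For completeness, we include a proof of Theorem~\ref{thm:Lower}. The argument is Welch's bound \cite{Welch74}, applied as in \cite{AKMMR06,Schmidt17}.

\begin{proof}[Proof of Theorem~\ref{thm:Lower}]
Put $L\coloneqq\lfloor N/3\rfloor$, and consider the windows $(x_j,\ldots,x_{j+L-1})$ for $0\le j<2L$. Their Gram matrix has trace $2L^2$ and rank at most $L$. Its squared Frobenius norm is therefore at least $4L^3$. The diagonal contributes $2L^3$. There are fewer than $4L^2$ other entries, each of magnitude at most $C_2(x;N)$. Hence $C_2(x;N)^2\ge L/2$.
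\end{proof}

\begin{remark}[No deterministic splitting]
\label{rem:Comb}
Theorem~\ref{thm:Splitting} has no counterpart for all vectors of Euclidean norm $\sqrt m$. Let $m=a^2$, let $H$ be the Hartley matrix, and let $\xi$ equal $\sqrt a$ at the multiples of $a$ and zero elsewhere. This is the comb of \cite{DS89}, and $H\xi=\xi$. If $\xi=\beta+\gamma$, then
\[
 m=\langle\beta,\xi\rangle+\langle H\gamma,\xi\rangle
 \le a^{3/2}\bigl(\norm\beta_\infty+\norm{H\gamma}_\infty\bigr).
\]
Thus $\nu(\xi)\ge m^{1/4}$. The proof of Theorem~\ref{thm:Splitting} avoids this obstruction because it uses the incoherence of the two bases only inside a trace.
\end{remark}

\subsection{Further questions}
\label{sec:Questions}

\paragraph{Peak sidelobes.}
The proof of Theorem~\ref{thm:Lower} uses truncated sums, so it gives no lower bound for $\PSL$. Corollary~\ref{cor:PSL} leaves open whether the minimum peak sidelobe level is $\Theta(\sqrt N)$ or smaller. We have not tried to optimize its constant.

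\paragraph{Higher orders.}
The lower bound $\Omega(\sqrt N)$ holds for the correlation measure of every fixed even order \cite{AKMMR06}. Already at order four, there are about $N^3$ choices of lags, and the covariance of the resampled signs cannot cancel the resulting errors. Our method does not determine the minimum in that case.

\paragraph{Irrevocable choices.}
Our construction revises earlier signs, although at rates that tend to zero. The rules of \cite{BS20,Wengiel26} never do so.

\begin{question}[Online construction]
Is there an algorithm that outputs $x_0,x_1,\ldots$ irrevocably, spends time polynomial in $t$ on $x_t$, and guarantees $C_2(x;N)=O(\sqrt N)$ for every $N$?
\end{question}

\begin{thebibliography}{99}
\small

\bibitem{ALO15}
Z.~Allen-Zhu, Z.~Liao and L.~Orecchia.
Spectral sparsification and regret minimization beyond matrix multiplicative updates.
In \emph{STOC}, 2015.

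\bibitem{AKMMR06}
N.~Alon, Y.~Kohayakawa, C.~Mauduit, C.~G.~Moreira and V.~R\"odl.
Measures of pseudorandomness for finite sequences: minimal values.
\emph{Combin. Probab. Comput.} 15, 2006.

\bibitem{AKMMR07}
N.~Alon, Y.~Kohayakawa, C.~Mauduit, C.~G.~Moreira and V.~R\"odl.
Measures of pseudorandomness for finite sequences: typical values.
\emph{Proc. Lond. Math. Soc.} 95, 2007.

\bibitem{ALS10}
N.~Alon, S.~Litsyn and A.~Shpunt.
Typical peak sidelobe level of binary sequences.
\emph{IEEE Trans. Inform. Theory} 56, 2010.

\bibitem{ACMBMAV07}
K.~M.~R.~Audenaert et al.
Discriminating states: the quantum Chernoff bound.
\emph{Phys. Rev. Lett.} 98, 2007.

\bibitem{BBMST20}
P.~Balister, B.~Bollob\'as, R.~Morris, J.~Sahasrabudhe and M.~Tiba.
Flat Littlewood polynomials exist.
\emph{Ann. of Math.} 192, 2020.

\bibitem{BS20}
N.~Bansal and J.~Spencer.
On-line balancing of random inputs.
\emph{Random Structures Algorithms} 57, 2020.

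\bibitem{Bhatia97}
R.~Bhatia.
\emph{Matrix Analysis}. Springer, 1997.

\bibitem{CMS02}
J.~Cassaigne, C.~Mauduit and A.~S\'ark\"ozy.
On finite pseudorandom binary sequences VII: the measures of pseudorandomness.
\emph{Acta Arith.} 103, 2002.

\bibitem{DS89}
D.~L.~Donoho and P.~B.~Stark.
Uncertainty principles and signal recovery.
\emph{SIAM J. Appl. Math.} 49, 1989.

\bibitem{JY06}
J.~Jedwab and K.~Yoshida.
The peak sidelobe level of families of binary sequences.
\emph{IEEE Trans. Inform. Theory} 52, 2006.

\bibitem{Kathuria26}
T.~Kathuria.
A walk from free probability to matrix discrepancy I: Matrix Spencer.
arXiv:2609.18914, 2026.

\bibitem{Krivine79}
J.-L.~Krivine.
Constantes de Grothendieck et fonctions de type positif sur les sph\`eres.
\emph{Adv. Math.} 31, 1979.

\bibitem{LV10}
Y.~Lyubarskii and R.~Vershynin.
Uncertainty principles and vector quantization.
\emph{IEEE Trans. Inform. Theory} 56, 2010.

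\bibitem{MS97}
C.~Mauduit and A.~S\'ark\"ozy.
On finite pseudorandom binary sequences I: measure of pseudorandomness, the Legendre symbol.
\emph{Acta Arith.} 82, 1997.

\bibitem{Mercer06}
I.~D.~Mercer.
Autocorrelations of random binary sequences.
\emph{Combin. Probab. Comput.} 15, 2006.

\bibitem{Mercer16}
I.~D.~Mercer.
Bounding the peak sidelobe level of binary sequences of all lengths.
\emph{IEEE Trans. Inform. Theory} 62, 2016.

\bibitem{MoonMoser68}
J.~W.~Moon and L.~Moser.
On the correlation function of random binary sequences.
\emph{SIAM J. Appl. Math.} 16, 1968.

\bibitem{PV23}
L.~Pesenti and A.~Vladu.
Discrepancy minimization via regularization.
In \emph{SODA}, 2023.

\bibitem{Pisier86}
G.~Pisier.
Probabilistic methods in the geometry of Banach spaces.
In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.

\bibitem{Sarwate84}
D.~V.~Sarwate.
An upper bound on the aperiodic autocorrelation function for a maximal-length sequence.
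\emph{IEEE Trans. Inform. Theory} 30, 1984.

\bibitem{Schmidt12}
K.-U.~Schmidt.
Binary sequences with small peak sidelobe level.
\emph{IEEE Trans. Inform. Theory} 58, 2012.

\bibitem{Schmidt14}
K.-U.~Schmidt.
The peak sidelobe level of random binary sequences.
\emph{Bull. Lond. Math. Soc.} 46, 2014.

\bibitem{Schmidt16}
K.-U.~Schmidt.
Sequences with small correlation.
\emph{Des. Codes Cryptogr.} 78, 2016.

\bibitem{Schmidt17}
K.-U.~Schmidt.
The correlation measures of finite sequences: limiting distributions and minimum values.
\emph{Trans. Amer. Math. Soc.} 369, 2017.

\bibitem{Spencer85}
J.~Spencer.
Six standard deviations suffice.
\emph{Trans. Amer. Math. Soc.} 289, 1985.

\bibitem{Vershynin18}
R.~Vershynin.
\emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{Welch74}
L.~R.~Welch.
Lower bounds on the maximum cross correlation of signals.
\emph{IEEE Trans. Inform. Theory} 20, 1974.

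\bibitem{Wengiel26}
N.~Wengiel.
Online discrepancy for sub-exponential product distributions via regularization.
arXiv:2608.10040, 2026.

\end{thebibliography}
\end{document}
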